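# Mixing of the Gibbs measure for the NLS equation coupled to a heat bath of finite rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the nonlinear Schrödinger equation on the circle to a Langevin heat bath whose friction and noise act along finitely many smooth profiles. We prove that the Gibbs measure is ergodic, and then also mixing, exactly when the profiles are not all multiples of one Fourier mode. In particular, one Brownian motion acting in an arbitrarily short interval suffices. The Markov semigroup never has a spectral gap. The proof combines a control property of the linearized flow, obtained by resonant decomposition, with the classical KMS identity.

*Keywords:* Mixing; Gibbs measure; Nonlinear Schrödinger equations; Heat bath; Control property.

**Contents.** 1. Introduction. 2. Control property along rough trajectories. 3. Poisson algebra of the heat bath. 4. Rigidity of hidden functions. 5. Mixing. Appendix A. Well-posedness and invariance.

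## 1. Introduction

*Return to equilibrium* is a basic expectation of statistical mechanics: a Hamiltonian system should relax to its Gibbs state once a small part of it touches a heat bath. For systems with finitely many degrees of freedom this has been proved in considerable generality. For nonlinear Hamiltonian PDEs, the ergodic theorems known to us all use a friction that reaches every high frequency.

This paper treats a bath of finite rank, for the nonlinear Schrödinger (NLS) equation on $\mathbb T=\mathbb R/2\pi\mathbb Z$. Put $\langle u,v\rangle=\operatorname{Re}\int_{\mathbb T}u\bar v$ and
$$H(u)=\frac12\int_{\mathbb T}(|u_x|^2+|u|^2)+\mathcal U(u),\qquad \mathcal U(u)=\int_{\mathbb T}U(|u|^2).$$
Then $\nabla H(u)=-u_{xx}+u+F(u)$ with $F(u)=2U'(|u|^2)u$. The equation is
$$du=-i\nabla H(u)\,dt-\sum_{j=1}^J\langle\nabla H(u),\chi_j\rangle\chi_j\,dt+\sqrt2\sum_{j=1}^J\chi_j\,dW_j.\tag{1.1}$$

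The first term is the NLS vector field. The other two are friction and noise, balanced by the fluctuation–dissipation relation. Both act in the real span of the $\chi_j$. All remaining degrees of freedom feel the bath only through the Hamiltonian motion.

The result is formulated in Section 1.1, compared with the literature in Section 1.2, and its proof is outlined in Section 1.3.

### 1.1. Setup and main theorem

We make two assumptions.

- **(S1)** (Nonlinearity) $U$ is a real polynomial of degree $m+1\ge2$ with positive leading coefficient. We write $p=2m+1$ for the degree of $F$.
- **(S2)** (Bath structure) The profiles $\chi_1,\dots,\chi_J$ belong to $C^\infty(\mathbb T;\mathbb C)$, and $W_1,\dots,W_J$ are independent standard real Brownian motions.

Setting (S1) includes every defocusing odd power $F(u)=|u|^{p-1}u$, $p\ge3$. By rescaling $u$, it also covers every temperature.

Let $e_k=(2\pi)^{-1/2}e^{ikx}$ and $\lambda_k=(1+k^2)^{1/2}$. Let $\mu_0$ be the law of $\sum_k\lambda_k^{-1}\xi_ke_k$, where the real and imaginary parts of the $\xi_k$ are independent standard Gaussians. The Gibbs measure is
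$$\mu=Z^{-1}e^{-\mathcal U}\mu_0.$$
For $\mu$-almost every $u_0$, equation (1.1) has almost surely a unique global solution, and $\mu$ is invariant (Appendix A). Thus $P_tf(u_0)=\mathbb Ef(u(t))$ is a contraction semigroup on $L^2(\mu)$.

**Main Theorem.** *Under* (S1) *and* (S2), *the following are equivalent.*

(a) *There is no $k\in\mathbb Z$ such that $\chi_1,\dots,\chi_J$ all belong to $\mathbb Ce^{ikx}$.*

(b) *The measure $\mu$ is ergodic: if $f\in L^2(\mu)$ and $P_tf=f$ for all $t\geq0$, then $f$ is constant.*

(c) *The measure $\mu$ is mixing: for all $f,g\in L^2(\mu)$,*
$$\lim_{t\to\infty}\int (P_tf)\,g\,d\mu=\int f\,d\mu\int g\,d\mu.$$

*Moreover, for any profiles and any $t>0$, the norm of $P_t$ on $\{f\in L^2(\mu);\int f\,d\mu=0\}$ equals $1$.*

We know of no earlier ergodicity theorem for the Gibbs measure of a nonlinear Hamiltonian PDE in which both friction and noise have finite rank.

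**Remark 1.1.** Condition (a) holds for $J=1$ and any nonzero $\chi_1$ vanishing somewhere, however small its support. It also holds for $\chi_1=\cos nx$ with any $n\ge1$. Thus neither a symmetry nor an arithmetic property of the profiles obstructs ergodicity. The nonlinearity is essential here: for the linear equation, the second bath would leave the modes $k\ne\pm n$ untouched.

**Remark 1.2** (Scope). The last assertion rules out any rate of mixing that is uniform on $L^2(\mu)$. Exceptional initial data cannot be avoided either: if all profiles are even, then even data stay even. We do not treat higher dimensions, baths at unequal temperatures, or focusing Gibbs measures with a mass cutoff.

Two consequences of (c) are immediate. If the law of $u_0$ is absolutely continuous with respect to $\mu$, then $\mathbb P(u(t)\in A)\to\mu(A)$ for every Borel set $A$. Also, by Birkhoff's theorem, the time averages of any $f\in L^1(\mu)$ converge almost surely to $\int f\,d\mu$, for $\mu$-almost every $u_0$.

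### 1.2. Prior works

#### 1.2.1. Finite Hamiltonian systems

Jakšić and Pillet [14] proved return to equilibrium for finite-dimensional systems coupled to a Gaussian reservoir. Eckmann, Pillet and Rey-Bellet [10] treated anharmonic chains with baths at the two ends. There, hypoellipticity gives smooth transition densities, a tool with no direct counterpart for (1.1).

#### 1.2.2. Gibbs measures of Hamiltonian PDEs

Gibbs measures for the NLS on $\mathbb T$ were studied by Lebowitz, Rose and Speer [16], and their invariance is due to Bourgain [3]. The isolated flow conserves the mass and is not ergodic.

Lebowitz, Mounaix and Wang [15] proved exponential relaxation for a frequency-truncated NLS with a bath. Carlen, Fröhlich and Lebowitz [5] treated the untruncated equation; see also [6]. Their noise weakens at high frequency but acts on every mode. Tolomeo [22] proved unique ergodicity for damped hyperbolic equations with space-time white noise.

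The closest model to ours is that of Rey-Bellet and Thomas [20], a nonlinear wave equation coupled to finitely many reservoir variables. They constructed the dynamics and an invariant Gibbs state at equal temperatures, but did not establish its ergodicity. The Main Theorem answers the corresponding question for the NLS, for every smooth Langevin bath of finite rank.

#### 1.2.3. Damped equations with degenerate noise

Following Hairer and Mattingly [13], degenerate noise has mostly been studied in equations that dissipate high frequencies. For the damped NLS, polynomial mixing goes back to Debussche and Odasso [9]. Chen, Xiang, Zhang and Zhao [8] obtained exponential mixing with damping and bounded noise localized in space.

More recent results cover bounded noise on two modes (Chen, Xiang and Zhang [7]), the three-dimensional cubic NLS (Liu, Lu and Shi [18]), the whole space (Nersesyan and Pan [19]) and the cubic wave equation (Liu and Lu [17]). In each of these the linear damped group decays exponentially. For (1.1) the linear part is a finite-rank perturbation of a skew-adjoint operator, so this is impossible.

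### 1.3. Difficulties and the strategy

Our starting point is the central mechanism of [8]. Along an NLS trajectory, the resonant part of the linearized potential only produces a scalar phase, and the rest is negligible at high frequency. Together with a Carleman estimate, this gives a control property along trajectories, from which mixing is deduced.

In [8] the last deduction uses a compact attracting set and a contractive coupling. Neither is available without high-frequency damping. We keep the control mechanism and replace the passage from control to mixing:
$$\left.\begin{array}{r}\text{resonant decomposition}\ \Rightarrow\ \text{control property (Thm. 2.1)}\\[2pt] \text{Poisson brackets}\ \Rightarrow\ \text{local observables (Thm. 3.3)}\end{array}\right\}\Rightarrow\ \text{rigidity (Thm. 4.1)}\ \Rightarrow\ \text{mixing}.$$

**Mixing via rigidity.** Every weak limit point of $P_tf$ is *hidden* from the bath: it is constant in the directions $\chi_j$, and stays so under the Hamiltonian flow. This step is in the spirit of Foguel's theorem on contractions [11]. It remains to show that hidden functions are constant.

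**Local observables via brackets.** Hidden functions are only measurable, so we can differentiate them only by integration by parts. The vector fields we need have the regularity $H^{1/2-}$ of a Gibbs sample, while the Cameron–Martin space is $H^1$. Their divergence is therefore problematic.

We avoid it by using Hamiltonian vector fields only. Formally, the divergence of such a field with respect to $\mu$ is the time derivative of its Hamiltonian. This is the classical KMS identity of Gallavotti and Verboven [12], studied for PDEs by Ammari and Sohinger [2]. Once integrated in time, it is stable under weak notions of convergence.

We use the identity to define the functionals that Poisson-commute with all hidden functions. Taking brackets, as in the saturation method of Agrachev and Sarychev [1, 21], shows that these include many local polynomial observables.

**Rigidity via control.** Brackets of local observables never leave the support of the profiles. The control property takes us beyond it: near a typical state, the whole field is a smooth function of the history of these observables. It follows that linear functionals also commute with hidden functions, which must then be constant.

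The resonant decomposition is used a second time to show that the moduli of high Fourier modes are almost conserved. This excludes a spectral gap.

### 1.4. Organization of the paper

Section 2 proves the control property. Section 3 constructs the Poisson algebra, and Section 4 combines the two to prove rigidity. The Main Theorem is proved in Section 5. Appendix A contains the Cauchy theory.

### 1.5. A guide to notations

*• Parameters.* An integer $d\ge p+1$, depending only on $p$ and the profiles, is chosen at the start of Section 3. If (a) fails, take $d=p+1$. We fix
$$\tfrac12-\tfrac1{2d}<\sigma<\alpha<\tfrac12.$$
The phase space is $H^\sigma=H^\sigma(\mathbb T;\mathbb C)$, regarded as a real Hilbert space. Its open ball of radius $R$ about $0$ is $B_R$. Gradients and adjoints refer to $\langle\cdot,\cdot\rangle$.

*• Function spaces.* Let $S(t)=e^{it(\partial_x^2-1)}$, and let $\Pi_N$ project onto $E_N=\operatorname{span}_{\mathbb C}\{e_k;|k|\le N\}$. Functions in $C^{\alpha'}$ with $\alpha'>\sigma$ are bounded multipliers of $H^\sigma$. For $\alpha'<1/2$ and $q<\infty$, we have $\Pi_Nu\to u$ in $L^q(\mu_0;C^{\alpha'})$.

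On a time interval of length at most $2$, put $\mathcal Y=L^\infty_tH^\sigma\cap L^{2d}_tL^\infty$. The product rule in $H^\sigma\cap L^\infty$ gives
$$\|u_1\cdots u_l\|_{L^2_tH^\sigma}\le C\prod_{j=1}^l\|u_j\|_{\mathcal Y},\qquad l\le d.\tag{1.2}$$

*• The Hamiltonian flow.* We denote by $\Phi_t$ the flow of $u_t=-i\nabla H(u)$. By Appendix A it is global almost everywhere and preserves $\mu$. On $B_R$, for $|t|\le\tau(R)$, the map $u\mapsto\Phi_\cdot u\in\mathcal Y$ is smooth with bounded derivatives of all orders, and
$$\|\Phi_tu\|_{H^\sigma}\le\|u\|_{H^\sigma}+C_R|t|^{1/2}.$$
The operators $D\Phi_t(u)^{\pm1}$ and their $u$-derivatives are uniformly bounded and strongly continuous in $t$. The flow is symplectic:
$$D\Phi_t(u)^*=-i\,D\Phi_t(u)^{-1}\,i.\tag{1.3}$$

*• Functionals.* A *test function* is a smooth function on $H^\sigma$ with bounded support and bounded derivatives of all orders. A *cylindrical function* is $\varphi\circ\Pi_N$, where $\varphi$ is smooth on $E_N$ and bounded with all its derivatives. For smooth $\zeta$, let $\partial_\zeta$ be the directional derivative, and set
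$$\partial_\zeta H(u)=\langle\zeta-\zeta'',u\rangle+\langle\zeta,F(u)\rangle,\qquad \partial_\zeta^*g=-\partial_\zeta g+g\,\partial_\zeta H.$$
We write $X_K=-i\nabla K$ and $\{K,K'\}=DK'\cdot X_K$. The linear functional $\ell_\zeta(u)=\langle i\zeta,u\rangle$ has $X_{\ell_\zeta}=\zeta$.

## 2. Control property along rough trajectories

We consider the linear equation
$$iv_t+v_{xx}-v=V_1v+V_2\bar v+B(t)v,\qquad 0\le t\le T.\tag{2.1}$$
Here $V_1,V_2\in L^1(0,T;C^\alpha)$, the potential $V_1$ is real, and $B$ is a norm-continuous family of compact real-linear operators on $H^\sigma$. Let $\mathcal R(t)$ be the solution operator, which is bounded and invertible on $H^\sigma$.

If $B=0$, then $\langle iv,v'\rangle$ is constant for any two solutions. Hence $\mathcal R(t)^*=-i\mathcal R(t)^{-1}i$ is also bounded on $H^\sigma$.

**Theorem 2.1** (Control property). *Let $B=0$ and $V_1,V_2\in C([0,T];C^\alpha)$. Let $\beta\in C^\infty(\mathbb T)$ be nonnegative and not identically zero. Then the Gramian*
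$$\Gamma=\int_0^T\mathcal R(t)^*\beta\,\mathcal R(t)\,dt$$
*is an isomorphism of $H^\sigma$.*

We show first that $\Gamma$ is a compact perturbation of a positive multiple of the identity, and then that it is injective.

### 2.1. Resonant decomposition

The next lemma is a form of the decomposition in [8, Section 4.3], adapted to potentials below $H^{1/2}$.

We shall use the following fact. A strong integral of compact operators on a Hilbert space, with integrable norms, is compact. Indeed, by dominated convergence it maps weakly null sequences to null sequences.

**Lemma 2.2.** *Let $\theta(t)=\frac1{2\pi}\int_0^t\int_{\mathbb T}V_1$. Then $\mathcal R(t)-e^{-i\theta(t)}S(t)$ is compact on $H^\sigma$ for each $t$.*

**Proof of Lemma 2.2.** The function $y=e^{i\theta}S(-t)v$ solves $y'=\mathcal V(t)y$, where
$$\mathcal V(t)y=-iS(-t)\Big[(V_1-\theta')S(t)y+e^{2i\theta}V_2\overline{S(t)y}+e^{i\theta}B(t)\big(e^{-i\theta}S(t)y\big)\Big].$$
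We claim that $Q(t)=\int_0^t\mathcal V(s)\,ds$ is compact. This is clear for the third term.

For the first two terms, approximate the potentials by their Fejér means in $L^1(0,T;C^{\alpha'})$, with $\sigma<\alpha'<\alpha$. It then suffices to consider a potential $c(s)e^{inx}$ with $c\in L^1$. In the first term $n\neq0$, because $V_1-\theta'$ has mean zero. Up to the factor $-i$, the two operators act by
$$ze_k\mapsto z\Big(\int_0^tc(s)e^{is(2kn+n^2)}ds\Big)e_{k+n},\qquad ze_k\mapsto\bar z\Big(\int_0^tc(s)e^{is(\lambda_k^2+\lambda_{n-k}^2)}ds\Big)e_{n-k}.$$
Both coefficients tend to zero as $|k|\to\infty$, by the Riemann–Lebesgue lemma. This proves the claim.

Integration by parts gives
$$y(t)-y(0)=Q(t)y(t)-\int_0^tQ(s)\mathcal V(s)y(s)\,ds,$$
and the right side is a compact operator applied to $y(0)$. ∎

### 2.2. Completing the proof of Theorem 2.1

By Lemma 2.2 and the formula for the adjoint, $\mathcal R(t)^*-e^{i\theta(t)}S(-t)$ is compact too. So $\Gamma$ differs from $\int_0^TS(-t)\beta S(t)\,dt$ by a compact operator. The claim in the preceding proof, applied to the potential $\beta$, now gives
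$$\Gamma=\Big(\frac T{2\pi}\int_{\mathbb T}\beta\Big)I+\text{compact}.$$

For injectivity we use a special case of the Carleman estimate [8, Proposition 2.4].

> Given $T>0$ and a nonempty open set $\mathcal I\subset\mathbb T$, there are a smooth function $A>0$ on $\mathbb T$ and constants $C,s_0$ such that, with $\varpi=A(x)/(t(T-t))$,
> $$s^3\int_0^T\!\!\int_{\mathbb T}e^{-2s\varpi}|v|^2\le C\int_0^T\!\!\int_{\mathbb T}e^{-2s\varpi}|iv_t+v_{xx}|^2$$
> for all $s\ge s_0$ and all smooth $v$ vanishing on $[0,T]\times\mathcal I$.

Suppose $\Gamma v_0=0$ and let $v=\mathcal R(\cdot)v_0$. Then $\iint\beta|v|^2=0$, so $v$ vanishes where $\beta>0$. Apply the estimate to space-time mollifications of $v$, on a smaller time interval and with $\mathcal I\Subset\{\beta>0\}$.

Since $v\in L^2_{t,x}$ and $|iv_t+v_{xx}|\le C|v|$, the estimate passes to the limit. For large $s$ it forces $v=0$ on that time interval. Hence $v_0=0$, and the Fredholm alternative concludes the proof. ∎

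## 3. Poisson algebra of the heat bath

In Sections 3 and 4 we assume (a). We begin by selecting a smooth function $\chi$ of nonconstant modulus.

Observe that if $\zeta_0\ne0$, $\zeta$ and $\zeta_0+\zeta$ are continuous functions of constant modulus, then $\zeta/\zeta_0$ takes at most two values and is therefore constant. There are two cases.

- **Case 1.** Some real linear combination of the profiles has nonconstant modulus. Call it $\chi$.
- **Case 2.** No such combination exists. By the observation, all profiles are complex multiples of one nonzero profile $\chi_0$, of constant modulus. By (a), $\chi_0$ is not a multiple of a Fourier mode. Since these multiples are the only eigenfunctions of $\partial_x^2$ with constant modulus, $\chi_0''/\chi_0$ is not constant. So one of $i\chi_0''$ and $\chi_0+i\chi_0''$ has nonconstant modulus. Call it $\chi$.

Put $r=|\chi|^2$. Where $\chi\ne0$, put $e=\chi/|\chi|$ and $w=\bar eu$. By Sard's theorem, $r$ attains a positive regular value. Let $x_1,\dots,x_n$ be its preimages, and fix $d=\max\{n,p+1\}$.

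**Definition 3.1.** A function $f\in L^\infty(\mu)$ is *hidden* if
$$\int(f\circ\Phi_t)\,\partial^*_{\chi_j}g\,d\mu=0$$
for all $t\in\mathbb R$, all $j$ and all test functions $g$.

If $f$ is hidden, then so is $f\circ\Phi_t$. The next definition expresses the relation $\{K,f\}=0$ without differentiating $f$.

**Definition 3.2.** The space $\mathfrak h_R$ consists of the pairs $(K,Y)\in L^1(B_R,\mu;\mathbb R\times H^\sigma)$ such that
$$\frac d{dt}\Big|_{t=0}\int fg\,(K\circ\Phi_t)\,d\mu=-\int f\,Dg\cdot Y\,d\mu\tag{3.1}$$
for every hidden $f$ and every test function $g$ supported in some $B_{R'}$, $R'<R$. Existence of the derivative is part of the condition. We write $K\in\mathfrak h_R$ if $(K,X_K)\in\mathfrak h_R$.

Two classes of functionals will occur.

- A functional $K$ on $B_R$ is *regular* if $K$ and $X_K\colon B_R\to H^\sigma$ are smooth and bounded with all their derivatives.
- A *local polynomial* is $K(u)=\int_{\mathbb T}G(x,u(x))\,dx$, where $G$ is a real polynomial of degree at most $d$ in $(\operatorname{Re}u,\operatorname{Im}u)$ with smooth coefficients.

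A local polynomial need not be regular, since $H^\sigma$ is not an algebra. However, $X_K(u)\in H^\sigma$ when $u\in C^\alpha$, with a polynomial bound in $\|u\|_{C^\alpha}$. Let $\mathfrak p$ be the space of local polynomials that belong to $\mathfrak h_R$ for every $R$.

**Theorem 3.3** (Local observables). *For every $\varphi\in C_c^\infty((0,\infty);\mathbb C)$ and $1\le l\le n$, the functional $u\mapsto\operatorname{Re}\int_{\mathbb T}\varphi(r)\,w^l\,dx$ belongs to $\mathfrak p$.*

The starting point is the set
$$\mathcal A=\{\zeta\in C^\infty(\mathbb T);\ \ell_\zeta\in\mathfrak p\}.$$
Since $\partial_t(\ell_\zeta\circ\Phi_t)=-(\partial_\zeta H)\circ\Phi_t$, identity (3.1) for $\ell_\zeta$ reads
$$\int f\,\partial_\zeta^*g\,d\mu=0.\tag{3.2}$$
In particular, all profiles belong to $\mathcal A$.

### 3.1. The integrated KMS identity

For $R'<R$, choose $t_0=t_0(R',R)\le\tau(R)$ so that $\Phi_s(B_{R'})\subset B_{(R+R')/2}$ for $|s|\le t_0$. If $g$ is a test function supported in $B_{R'}$, then $g^s=g\circ\Phi_{-s}$, extended by zero outside $B_R$, is again a test function. Put also $f^s=f\circ\Phi_{-s}$.

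**Lemma 3.4.** *A pair $(K,Y)\in L^1$ belongs to $\mathfrak h_R$ if and only if*
$$\int fg\,(K\circ\Phi_t-K)\,d\mu=-\int_0^t\!\!\int f^s\,Dg^s\cdot Y\,d\mu\,ds,\qquad|t|<t_0,\tag{3.3}$$
*for all $R',f,g$ as in Definition 3.2. Consequently:*

(1) *$\mathfrak h_R$ is a closed linear subspace of $L^1$.*

(2) *If $(K,Y)\in\mathfrak h_R$ and $|t|<t_0$, then $(K\circ\Phi_t,\ D\Phi_t^{-1}\,Y\circ\Phi_t)\in\mathfrak h_{R'}$.*

**Proof of Lemma 3.4.** Let $M(s)=\int fg\,(K\circ\Phi_s)\,d\mu$. By invariance of $\mu$,
$$M(s+t)=\int f^sg^s\,(K\circ\Phi_t)\,d\mu.$$
Thus (3.1), applied to $(f^s,g^s)$, gives $M'(s)=-\int f^sDg^s\cdot Y\,d\mu$.

For any $Y\in L^1$ this last integral is continuous in $s$. Indeed, $f^s$ is bounded and continuous in measure, and $Dg^s\cdot Y$ is pointwise continuous and dominated by $C\|Y\|_{H^\sigma}$. This proves the equivalence.

Assertion (1) follows because (3.3) is stable under $L^1$ limits. Assertion (2) is the formula for $M'(t)$ after the change of variables $u\mapsto\Phi_tu$. ∎

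### 3.2. Chain rule and brackets

Let $K\in\mathfrak h_R$ be regular or a local polynomial, and let $\rho\in C_c^\infty(-t_0,t_0)$. On $B_{R'}$ define
$$K^\rho=\int\rho(t)\,K\circ\Phi_t\,dt.$$
By (1.3),
$$X_{K^\rho}=\int\rho(t)\,Y_t\,dt,\qquad Y_t(u)=D\Phi_t(u)^{-1}X_K(\Phi_tu).\tag{3.4}$$

In both cases $K^\rho$ is regular. For a local polynomial this follows from (1.2), which makes $u\mapsto X_K(\Phi_\cdot u)$ smooth with values in $L^2_tH^\sigma$. By Lemma 3.4, $K^\rho\in\mathfrak h_{R'}$.

Since $K^\rho\circ\Phi_t=K^{\rho(\cdot-t)}$, the functional $L=K^\rho$ has the regular time derivative $\dot L=-K^{\rho'}$. For functionals with such a derivative, (3.1) becomes
$$\int f\,\mathcal D_Lg\,d\mu=0,\qquad\mathcal D_Lg:=Dg\cdot X_L+\dot Lg.\tag{3.5}$$
Note that $\mathcal D_Lg$ is again a test function.

**Lemma 3.5** (Chain rule). *If $K_1,\dots,K_l\in\mathfrak h_R$ are regular and $\Theta\in C^\infty(\mathbb R^l)$, then $\Theta(K_1,\dots,K_l)\in\mathfrak h_R$.*

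**Proof of Lemma 3.5.** Put $L_j=K_j^\rho$ and $L=(L_1,\dots,L_l)$. Apply (3.5) to $L_j$ with the test function $g\,\partial_j\Theta(L)$, and sum over $j$. This gives
$$\int f\,\mathcal D_{\Theta(L)}g\,d\mu+\int fg\sum_{j,k}\partial_j\partial_k\Theta(L)\,\{L_j,L_k\}\,d\mu=0.$$
The double sum vanishes, because the Hessian is symmetric and the bracket is antisymmetric. Hence $\Theta(L)\in\mathfrak h_{R'}$.

Now let $\rho$ run through an approximate identity. Then $L_j\to K_j$ and $X_{L_j}\to X_{K_j}$ pointwise and boundedly. Lemma 3.4(1) concludes the proof, since $R'<R$ is arbitrary. ∎

**Lemma 3.6** (Brackets).

(1) *If $\zeta\in\mathcal A$, then $\partial_\zeta H\in\mathfrak p$.*

(2) *If $K,K'\in\mathfrak p$ and $\{K,K'\}$ has degree at most $d$, then $\{K,K'\}\in\mathfrak p$. In particular, $\partial_\zeta K=\{\ell_\zeta,K\}\in\mathfrak p$ for $\zeta\in\mathcal A$.*

**Proof of Lemma 3.6.** We work on a fixed ball and for small times. Let $K$ be any local polynomial and let $Y_t$ be as in (3.4). When $\Phi_tu\in C^\alpha$, put
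$$DY_t(u)v=\big(D[D\Phi_t^{-1}](u)v\big)X_K(\Phi_tu)+D\Phi_t(u)^{-1}\,DX_K(\Phi_tu)\,D\Phi_t(u)v.$$
Here $DX_K(\Phi_tu)$ acts by pointwise multiplication with coefficients in $C^\alpha$. Therefore
$$\|Y_t(u)\|_{H^\sigma}+\|DY_t(u)\|_{\mathcal L(H^\sigma)}\le C(1+\|\Phi_tu\|_{C^\alpha})^d.\tag{3.6}$$
By invariance, the right side is bounded in every $L^q(\mu)$, $q<\infty$, uniformly in $t$. By Lemma A.3, for almost every $u$ we have $Y_t(u)\to X_K(u)$ and $DY_t(u)\to DX_K(u)$ strongly as $t\to0$.

(1) By Lemma 3.4, the functional
$$\frac{\ell_\zeta-\ell_\zeta\circ\Phi_t}t=\frac1t\int_0^t(\partial_\zeta H)\circ\Phi_s\,ds$$
belongs to $\mathfrak h_R$ for small $t$. By the above, it converges in $L^1$ to $\partial_\zeta H$, together with its vector field.

(2) Put $L=K^\rho$ and $L'=(K')^\rho$. Their bracket is regular, and the symmetry of second derivatives gives
$$X_{\{L,L'\}}=DX_{L'}\,X_L-DX_L\,X_{L'}.\tag{3.7}$$
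By (1.3), $\{L,L'\}\circ\Phi_t=\{L\circ\Phi_t,L'\circ\Phi_t\}$. So the time derivative of $\{L,L'\}$ is $\{\dot L,L'\}+\{L,\dot L'\}$. It follows that
$$\mathcal D_{\{L,L'\}}=\mathcal D_L\mathcal D_{L'}-\mathcal D_{L'}\mathcal D_L,$$
and (3.5) gives $\{L,L'\}\in\mathfrak h_R$.

Let $\rho$ run through an approximate identity. Then $\{L,L'\}$ and the field (3.7) converge almost everywhere to $\{K,K'\}$ and $X_{\{K,K'\}}$. They are bounded in $L^2$ by (3.6), so the convergence holds in $L^1$. ∎

### 3.3. Completing the proof of Theorem 3.3

In the next lemma, $\chi$ may be any nonzero element of $\mathcal A$, and $r,e,w$ are defined from it as before. Write $w=a+ib$. For a real polynomial $G$ and a real $\varphi\in C_c^\infty(0,\infty)$, set
$$[\varphi;G]=\int_{\mathbb T}\varphi(r)\,G(a,b)\,dx.$$
A direct computation gives
$$\{[\varphi;G],[\varphi';G']\}=[\varphi\varphi';\ \partial_bG\,\partial_aG'-\partial_aG\,\partial_bG'].\tag{3.8}$$

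**Lemma 3.7** (Saturation). *If $0\ne\chi\in\mathcal A$, then $[\varphi;G]\in\mathfrak p$ for every $\varphi$ and every $G$ of degree at most $d$.*

**Proof of Lemma 3.7.** Let $\mathfrak g$ be the space of polynomials $G$ of degree at most $d$ such that $[\varphi;G]\in\mathfrak p$ for all $\varphi$. It contains the constants. Taking $\varphi'=1$ on $\operatorname{supp}\varphi$ in (3.8), we see that it is stable under brackets of degree at most $d$. Put $\mathsf U(a,b)=U(a^2+b^2)$.

*Step 1: degree one.* By Lemma 3.6, $\partial_\chi^{2m}H\in\mathfrak p$. Up to an additive constant and a positive factor, this functional is
$$Q=\int_{\mathbb T}r^m\big((2m+1)a^2+b^2\big)\,dx.$$
Let $h$ be real and smooth. The vector field of $\partial_{h\chi}Q$ is a nonzero real multiple of $ihr^m\chi$. That of $\partial_{ih\chi}Q$ is a nonzero real multiple of $hr^m\chi$.

By induction, $r^{2mj}\chi$ and $ir^{m+2mj}\chi$ lie in $\mathcal A$ for all $j\ge0$. Polynomial approximation in $C^1$, in the variable $r^{2m}$, and Lemma 3.4(1) now give
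$$\varphi(r)e\in\mathcal A,\qquad i\varphi(r)e\in\mathcal A$$
for all $\varphi$. This means that $a,b\in\mathfrak g$. In particular, $\mathfrak g$ is stable under $\partial_a$ and $\partial_b$.

*Step 2: degree two.* Differentiate $H$ a total of $2m$ times along directions of the form $\varphi(r)e$, or along directions of the form $i\varphi(r)e$. Since $2m\ge2$, the quadratic part of $H$ contributes only a constant. So $\partial_a^{2m}\mathsf U$ and $\partial_b^{2m}\mathsf U$ lie in $\mathfrak g$.

Up to constants and positive factors, these are $(2m+1)a^2+b^2$ and $a^2+(2m+1)b^2$. Hence $a^2,b^2\in\mathfrak g$.

*Step 3: degree three.* For $\zeta=\varphi(r)e$ we have
$$\partial_\zeta H=[\varphi;\partial_a\mathsf U]+\langle\zeta-\zeta'',u\rangle\in\mathfrak p.$$
Take $\varphi'=1$ on $\operatorname{supp}\varphi$. The bracket with $[\varphi';a^2/2]$ acts on integrands as $-\varphi'(r)\,a\,\partial_b$. Apply it $2m$ times. This annihilates the linear term and leaves $[\varphi;a^{2m}\partial_b^{2m}\partial_a\mathsf U]$.

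The polynomial $\partial_b^{2m}\partial_a\mathsf U$ is a nonzero multiple of $a$. Thus $a^{2m+1}\in\mathfrak g$, and differentiation gives $a^3\in\mathfrak g$.

*Step 4: induction.* If $a^l\in\mathfrak g$, repeated brackets with $b^2$ give all monomials of degree $l$. If moreover $1\le l<d$, the bracket of $a^3$ with $a^{l-1}b$ gives $a^{l+1}\in\mathfrak g$. ∎

**Proof of Theorem 3.3.** By Lemma 3.7, it suffices to show that the selected function $\chi$ lies in $\mathcal A$. This is clear in Case 1.

In Case 2, apply Lemma 3.7 to $\chi_0$. Since $|\chi_0|$ is constant, $\langle\chi_0,u+F(u)\rangle$ has the form $[\varphi;G]$ with $\deg G=p$, so it belongs to $\mathfrak p$. Subtracting $\partial_{\chi_0}H$ gives $\langle\chi_0'',u\rangle\in\mathfrak p$. Hence $i\chi_0''\in\mathcal A$, and so $\chi\in\mathcal A$. ∎

## 4. Rigidity of hidden functions

This section proves the following property of the Hamiltonian flow.

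**Theorem 4.1** (Rigidity). *Under* (a), *every hidden function is constant almost everywhere.*

### 4.1. Scheme of proof

Call $u_*\in H^\sigma$ *good* if two conditions hold:

- the map $t\mapsto\Phi_tu_*$ is continuous with values in $C^\alpha$ on some interval $[0,T]$, $T>0$;
- the $n$ numbers $(\bar eu_*)(x_j)$ are distinct.

The observables of Theorem 3.3 are weighted power sums of $w$ over the level sets of $r$. At a good point, Lagrange interpolation isolates one sheet of these level sets. Theorem 2.1 then provides local coordinates built from the observables.

This shows that a hidden function is constant near each good point. Finally, we join almost every pair of states by an arc of good points.

### 4.2. Reconstruction from the observables

**Proposition 4.2.** *Each good point $u_*$ is the center of a ball $B$ such that (3.2) holds for all hidden $f$, all smooth $\zeta$ and all test functions $g$ supported in $B$.*

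**Proof of Proposition 4.2.** Fix $R>\|u_*\|_{H^\sigma}+1$. Below, $T<t_0(R,2R)$ is sufficiently small.

*Step 1: isolating one sheet.* The preimage under $r$ of a small interval around $r(x_1)$ consists of disjoint arcs $\omega_j\ni x_j$, each mapped diffeomorphically onto that interval. Let $\kappa_j\colon\omega_1\to\omega_j$ satisfy $r\circ\kappa_j=r$, so that $\kappa_1$ is the identity. On $\omega_1$ define
$$M_l(u)=\frac1l\sum_{j=1}^n|\kappa_j'|\,(w\circ\kappa_j)^l,\qquad1\le l\le n.$$

For $h$ compactly supported in $\omega_1$, let $h^\sharp$ equal $h\circ\kappa_j^{-1}$ on $\omega_j$ and zero elsewhere. Then $h^\sharp$ is a function of $r$, and
$$\langle h,M_l(u)\rangle=\frac1l\operatorname{Re}\int_{\mathbb T}\overline{h^\sharp}\,w^l,\qquad\nabla\langle h,M_l(u)\rangle=h^\sharp e^l\,\bar u^{\,l-1}.\tag{4.1}$$
By Theorem 3.3, this functional belongs to $\mathfrak p$ when $h$ is smooth.

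Let $w_j(t,x)=(\bar e\,\Phi_tu_*)(\kappa_j(x))$. Since $u_*$ is good, these $n$ values remain distinct for $t\in[0,T]$ and $x$ in an arc around $x_1$. Choose a smooth $\beta\ge0$, $\beta\not\equiv0$, compactly supported in that arc. Define coefficients $c_l(t,x)$ by
$$\sum_{l=1}^nc_l\,z^{l-1}=\prod_{j=2}^n\frac{z-w_j}{w_1-w_j},$$
and put
$$\mathcal N(t,u)=\beta e\sum_{l=1}^nc_l(t)M_l(u).$$
The functions $\beta ec_l$ belong to $C([0,T];C^\alpha)$. The interpolation polynomial equals $1$ at $w_1$ and $0$ at the other $w_j$. Hence
$$D_u\mathcal N(t,\Phi_tu_*)\,v=\beta v.\tag{4.2}$$

*Step 2: local coordinates.* Let $\mathcal R(t)=D\Phi_t(u_*)$, and define on $B_R$
$$\mathcal G(u)=\int_0^T\mathcal R(t)^*\,\mathcal N(t,\Phi_tu)\,dt.$$
By (1.2), $\mathcal G\colon B_R\to H^\sigma$ is smooth with bounded derivatives.

For $z\in H^\sigma$ put $h_l(t)=\overline{\beta ec_l(t)}\,\mathcal R(t)z$, so that $\|h_l\|_{\mathcal Y}\le C\|z\|_{H^\sigma}$. By (4.1),
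$$\langle z,\mathcal G(u)\rangle=\sum_l\int_0^T\langle h_l(t),M_l(\Phi_tu)\rangle\,dt,\tag{4.3}$$
$$D\mathcal G(u)^*z=\sum_l\int_0^TD\Phi_t(u)^*\Big[h_l(t)^\sharp\,e^l\,\overline{\Phi_tu}^{\,l-1}\Big]\,dt.\tag{4.4}$$
By (1.2) and (1.3), the map $u\mapsto D\mathcal G(u)^*$ is smooth from $B_R$ to $\mathcal L(H^\sigma)$, with bounded derivatives. So $\langle z,\mathcal G\rangle$ is regular.

This functional also belongs to $\mathfrak h_R$. To see this, approximate $h_l$ in $L^2_tH^\sigma$ by smooth functions supported in a fixed compact subset of $\omega_1$. The corresponding functionals (4.3) lie in $\mathfrak h_R$, by Step 1 and Lemma 3.4. They converge in $L^1(B_R,\mu)$ together with their gradients (4.4). Indeed, $\Phi_tu$ is a multiplier of $H^\sigma$ with norm at most $C\|\Phi_tu\|_{C^\alpha}$, and the moments of this norm do not depend on $t$.

By (4.2),
$$D\mathcal G(u_*)=D\mathcal G(u_*)^*=\int_0^T\mathcal R(t)^*\beta\,\mathcal R(t)\,dt.$$
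This operator is invertible by Theorem 2.1. So $\mathcal G$ maps a small ball $B^1$ about $u_*$ diffeomorphically onto a neighborhood of $y_*=\mathcal G(u_*)$. We may also assume that $D\mathcal G(u)^*$ has a uniformly bounded inverse on $H^\sigma$ for $u\in B^1$.

*Step 3: recovering linear functionals.* Choose $\delta>0$ so that the ball of radius $2\delta$ about $y_*$ lies in $\mathcal G(B^1)$. Given $\zeta$, let $\Theta$ be a smooth function on $H^\sigma$ equal to $\ell_\zeta\circ\mathcal G^{-1}$ on the ball of radius $\delta$ about $y_*$. Put
$$K_N(u)=\Theta\big(y_*+\Pi_N(\mathcal G(u)-y_*)\big).$$
This is a smooth function of finitely many functionals $\langle z,\mathcal G\rangle$. By Lemma 3.5, $K_N\in\mathfrak h_R$.

Let $B^2\subset B^1$ be a ball about $u_*$ on which $\|\mathcal G-y_*\|_{H^\sigma}<\delta$. For $u\in B^2$, the points
$$u_N=\mathcal G^{-1}\big(y_*+\Pi_N(\mathcal G(u)-y_*)\big)$$
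lie in $B^1$ and converge to $u$. Therefore
$$K_N(u)=\ell_\zeta(u_N)\to\ell_\zeta(u),\qquad\nabla K_N(u)=D\mathcal G(u)^*\,\Pi_N\,[D\mathcal G(u_N)^*]^{-1}(i\zeta)\to i\zeta\quad\text{in }H^\sigma.$$
Both convergences are bounded on $B^2$.

The maps $\Phi_s$ are uniformly Lipschitz, and $\Phi_su_*\to u_*$ as $s\to0$. So there is a ball $B$ about $u_*$, independent of $\zeta$, with $\Phi_s(B)\subset B^2$ for all small $s$.

For $g$ supported in $B$ and small $t$, identity (3.3) for $K_N$ involves only values on $B^2$. Let $N\to\infty$, and then differentiate at $t=0$. This gives (3.2). ∎

**Lemma 4.3.** *Let $f\in L^\infty(\mu)$ satisfy (3.2) for all smooth $\zeta$ and all test functions supported in an open ball $B$. Then $f$ is constant almost everywhere on $B$.*

**Proof of Lemma 4.3.** Replacing $g$ by $ge^{\mathcal U}$ gives
$$\int f\,\big(\partial_\zeta g-g\,\langle\zeta-\zeta'',u\rangle\big)\,d\mu_0=0.$$
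Take $\zeta\in E_N$, and let $g$ be a product of functions of $\Pi_Nu$ and of $(I-\Pi_N)u$. By Fubini's theorem, $f$ has zero distributional gradient on almost every slice $B\cap(u+E_N)$. The slices are convex. So $f$ agrees almost everywhere on $B$ with a function $f_N$ of $(I-\Pi_N)u$, defined on $B+E_N$.

For $N'\ge N$, both $f_N$ and $f_{N'}$ are functions of $(I-\Pi_N)u$, and they agree almost everywhere on $B$. Hence they agree almost everywhere on $B+E_N$.

These sets increase to $H^\sigma$. Thus $f_N$, extended by zero, converges almost everywhere to a tail-measurable function that equals $f$ on $B$. Kolmogorov's zero-one law shows that it is constant. ∎

### 4.3. Completing the proof of Theorem 4.1

Let $f$ be hidden. Let $O$ be the open set of points near which $f$ is almost everywhere constant, and let $c(u)$ denote that constant. Every ball has positive measure, so $c$ is well defined and locally constant on $O$. By separability, $f=c$ almost everywhere on $O$. By Proposition 4.2 and Lemma 4.3, $O$ contains all good points.

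We claim that for $\mu_0\otimes\mu_0$-almost every $(u,u')$, the whole arc
$$u\cos\vartheta+u'\sin\vartheta,\qquad0\le\vartheta\le\pi/2,$$
consists of good points.

The continuity requirement is Lemma A.3. For $j\ne k$, the functional $\Lambda(u)=(\bar eu)(x_j)-(\bar eu)(x_k)$ is a nondegenerate complex Gaussian. So $\Lambda(u)$ and $\Lambda(u')$ are almost surely linearly independent over $\mathbb R$, and $\Lambda$ does not vanish on the arc. This proves the claim.

It follows that $O$ has full measure and that $c(u)=c(u')$ for almost every pair. Hence $f$ is constant. ∎

## 5. Mixing

We now prove the Main Theorem. The implication (c)⇒(b) is immediate. Section 5.1 proves (a)⇒(c), Section 5.2 proves (b)⇒(a), and Section 5.3 proves the last assertion.

### 5.1. From rigidity to mixing

By density, we may take $f$ cylindrical. Let $t_n\to\infty$. The functions $P_tf$ are uniformly bounded, and
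$$\|P_{t+s}f-P_tf\|_{L^2}\le\|P_sf-f\|_{L^2}\to0\qquad\text{as }s\to0.$$
So along a subsequence, $P_{t_n+t}f\rightharpoonup f_t$ in $L^2(\mu)$ for every $t\in\mathbb R$. The limit $f_t$ is bounded and weakly continuous in $t$. It suffices to show that $f_0$ is hidden, since Theorem 4.1 and invariance then give $f_0=\int f\,d\mu$.

*Step 1: the dissipation vanishes.* Apply (A.2) with $\rho(\cdot-t_n)$. Since $G_j$ is square integrable in time, the right side tends to zero. Hence
$$\int f_t\,\partial_{\chi_j}^*g\,d\mu=0\tag{5.1}$$
for all $t$ and all cylindrical $g$. Approximating $g$ by $g\circ\Pi_N$ extends (5.1) to test functions.

Passing to the limit in (A.1) and using (5.1), we also obtain
$$\frac d{dt}\int f_t\,g\,d\mu=-\int f_t\,Dg\cdot X_H\,d\mu\tag{5.2}$$
for cylindrical $g$.

*Step 2: transport by the Hamiltonian flow.* Let $g$ be a test function supported in $B_R$, and let $\Phi^N$ be the truncated Hamiltonian flow of Appendix A. Put $g_s^N=g\circ\Phi^N_{-s}\circ\Pi_N$.

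For $|s|$ smaller than a constant depending only on $R$, Lemma A.1 shows that $Dg_s^N$ is bounded uniformly in $N$, and that $g^N_s\to g\circ\Phi_{-s}$ almost everywhere. By (5.2),
$$\frac d{ds}\int f_{t-s}\,g_s^N\,d\mu=\int f_{t-s}\,Dg_s^N\cdot\big(-i\Pi_N[F(u)-F(\Pi_Nu)]\big)\,d\mu.$$
The right side tends to zero uniformly in $s$, because $F(\Pi_Nu)\to F(u)$ in $L^1(\mu;H^\sigma)$. Therefore $f_t=f_{t-s}\circ\Phi_s$ almost everywhere on $B_R$, for such $s$.

Almost every trajectory is bounded on compact time intervals, and $\Phi_s$ preserves null sets. Iterating with steps $s=t/n$, for $n$ large, gives $f_t=f_0\circ\Phi_t$ almost everywhere. By (5.1), $f_0$ is hidden. ∎

### 5.2. A conserved quantity for a single mode

Suppose that all profiles lie in $\mathbb Ce^{ikx}$. Put
$$I_M(u)=\sum_{|l|\le M}(l-k)\,|\hat u(l)|^2,\qquad\hat u(l)=\int_{\mathbb T}u\,\bar e_l.$$
Pairing $l$ with $-l$ shows that $I_M$ converges in $L^2(\mu_0)$ to a nonconstant function $I$.

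For $N\ge|k|$, the truncated system of Appendix A conserves $I_N$. Indeed, its Hamiltonian part conserves the truncated mass and momentum, while the bath changes only $\hat u(k)$, which does not occur in $I_N$.

The invariant measures $\mu_N$ have uniformly bounded densities with respect to $\mu_0$. Hence
$$\mathbb E_{\mu_N}\big|I_M(u^N(t))-I_M(u_0)\big|\le C\|I_M-I_N\|_{L^2(\mu_0)}.$$
Let $N\to\infty$, using Fatou's lemma, and then let $M\to\infty$. We obtain $I(u(t))=I(u_0)$ almost surely. Thus $P_tI=I$, and (b) fails. ∎

### 5.3. Absence of a spectral gap

Here the profiles are arbitrary. Write $\xi_k(u)=\lambda_k\hat u(k)$, and let $u_0$ have law $\mu$.

**Proposition 5.1.** *For every $t>0$,*
$$\lim_{k\to\infty}\mathbb E\big(|\xi_k(u(t))|-|\xi_k(u_0)|\big)^2=0.$$

**Proof of Proposition 5.1.** First let $R\ge1$ and $t\le\tau(R)$. Take a test function $0\le g\le1$ supported in $B_R$ and equal to $1$ on $B_{R/2}$. Put
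$$\gamma=g(u_0)\,\mathbf 1\{\textstyle\sup_{[0,1]}|W|\le R\}.$$

For fixed $W$, the derivative of $u(t)$ with respect to $u_0$ solves (2.1), with $B(t)$ of finite rank. By stationarity, the potentials belong to $L^1_tC^\alpha$ almost surely. Let $\theta=\theta(t)$ be the phase of Lemma 2.2, and set
$$A_k=e^{i\theta+i\lambda_k^2t}\,\xi_k(u(t)),\qquad\partial=\lambda_k^{-1}(\partial_{e_k}-i\partial_{ie_k}),$$
where $\partial$ acts on $u_0$. Gaussian integration by parts gives
$$\mathbb E\big[\gamma A_k\overline{\xi_k(u_0)}\big]=\mathbb E\big[\partial(\gamma A_k)-\gamma A_k\,\partial\mathcal U\big].$$

The functionals $g$, $\theta$ and $\mathcal U$ have bounded derivatives on $B_R$. So $\partial$ applied to any of them is $O(\lambda_k^{\sigma-1})$. Since $\mathbb E|A_k|$ is bounded, these terms vanish as $k\to\infty$.

Apply Lemma 2.2 to the weakly null sequences $\lambda_k^{-\sigma}e_k$ and $i\lambda_k^{-\sigma}e_k$. This gives
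$$e^{i\theta+i\lambda_k^2t}\,\partial\xi_k(u(t))\to2$$
almost surely and boundedly on $\{\gamma\ne0\}$. Therefore $\mathbb E[\gamma A_k\overline{\xi_k(u_0)}]\to2\,\mathbb E\gamma$.

The $\xi_k$ are independent and identically distributed under $\mu_0$, and $d\mu/d\mu_0$ is bounded. So the moments of $|\xi_k|$ under $\mu$ converge to their Gaussian values. In particular, $\mathbb E|A_k|^2=\mathbb E|\xi_k(u_0)|^2\to2$, and the fourth moments are bounded. Expanding the square yields
$$\limsup_{k\to\infty}\mathbb E|A_k-\xi_k(u_0)|^2\le C\big(\mathbb E(1-\gamma)\big)^{1/2},$$
with $C$ independent of $R$. The right side decays faster than any power of $R$.

For general $t$, divide $[0,t]$ into $n$ equal steps. By Lemma A.1 we may take $R$ to be a small positive power of $n$. Stationarity and the triangle inequality then give
$$\limsup_{k\to\infty}\big\|\,|\xi_k(u(t))|-|\xi_k(u_0)|\,\big\|_{L^2}\le n\cdot O(n^{-2}).$$
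Let $n\to\infty$. ∎

Now put $f_k=|\xi_k|-\int|\xi_k|\,d\mu$. Then $\|f_k\|_{L^2(\mu)}$ has a positive limit, while $\|P_tf_k-f_k\|_{L^2(\mu)}\to0$ by Proposition 5.1. So $P_t$ has norm $1$ on functions of mean zero. This completes the proof of the Main Theorem. ∎

## Appendix A. Well-posedness and invariance

The arguments here are standard. The local theory uses Strichartz estimates with loss, as in [4], and the global theory follows the method of [3].

The *truncated system* is (1.1) with $\mathcal U$ replaced by $\mathcal U\circ\Pi_N$ and $\chi_j$ by $\Pi_N\chi_j$. Its solutions are denoted by $u^N$, and its Gibbs measure by $\mu_N$. The densities $d\mu_N/d\mu_0$ are uniformly bounded and converge pointwise to $d\mu/d\mu_0$. The Hamiltonian flows $\Phi$ and $\Phi^N$ correspond to vanishing profiles.

### A.1. Local theory

Zygmund's inequality [23] states that $\|S(t)u\|_{L^4([-1,1]\times\mathbb T)}\le C\|u\|_{L^2}$. By Sobolev embedding, $S(\cdot)$ maps $H^{1/4+\varepsilon}$ into $L^4_tL^\infty$ and $H^{1/2+\varepsilon}$ into $L^\infty_tL^\infty$. Interpolation shows that it maps $H^\sigma$ into $L_t^{2d}L^\infty$.

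Let $\mathcal Z$ be the space of functions $S(t)y(t)$ with $y\in W^{1,1}_tH^\sigma$, normed by $\|y(0)\|_{H^\sigma}+\|y'\|_{L^1_tH^\sigma}$. By Minkowski's inequality, $\mathcal Z\hookrightarrow\mathcal Y\cap C_tH^\sigma$. A *solution* of (1.1) is required to satisfy $u-\sqrt2\sum_j\chi_jW_j\in\mathcal Z$ locally in time.

**Lemma A.1.** *For $R\ge1$ there is $\tau(R)\in[cR^{-C},1]$ with the following property. If $u_0\in B_R$ and $\sup_{[0,1]}|W|\le R$, then (1.1) has a unique solution on $[0,\tau(R)]$. It depends smoothly on $u_0$ with values in $\mathcal Y\cap C_tH^\sigma$, and each derivative is bounded in terms of $R$.*

*The same holds for the truncated systems, uniformly in $N$, and $u^N\to u$ whenever the initial data converge. Without the bath, negative times are allowed.*

**Proof of Lemma A.1.** Put $\eta=\sqrt2\sum_j\chi_jW_j$. Then $v=u-\eta$ solves
$$v_t-i(v_{xx}-v)=i(\eta_{xx}-\eta)-iF(v+\eta)-\sum_j\partial_{\chi_j}H(v+\eta)\,\chi_j.$$
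By (1.2), the right side is a continuous polynomial map of $v\in\mathcal Z$ into $L^2_tH^\sigma$. Passing to $L^1_tH^\sigma$ gains a factor $\tau^{1/2}$. The contraction principle with parameters gives existence, uniqueness and smooth dependence.

The projections $\Pi_N$ have norm one on $\mathcal Z$ and on $L^2_tH^\sigma$, and they converge strongly to the identity. This gives the statements on $u^N$. ∎

The same estimate gives the bound on $\|\Phi_tu\|_{H^\sigma}$ in Section 1.5. After decreasing $\tau(R)$, the bounds on the inverse follow from $D\Phi_t(u)^{-1}=D\Phi_{-t}(\Phi_tu)$. Finally, (1.3) expresses the conservation of $\langle iv,v'\rangle$ by the linearized equation, whose potentials lie in $L^1_tL^\infty$.

### A.2. Global solutions and dissipation

**Proposition A.2.** *For $\mu$-almost every $u_0$, the solution of (1.1) is almost surely global, and $u^N\to u$ in $C_{\rm loc}(\mathbb R^+;H^\sigma)$. The measure $\mu$ is invariant. For cylindrical $f$ and $g$,*
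$$\frac d{dt}\int(P_tf)\,g\,d\mu=-\int P_tf\,\Big(Dg\cdot X_H+\sum_j\partial_{\chi_j}^*\partial_{\chi_j}g\Big)\,d\mu.\tag{A.1}$$
*For each cylindrical $f$ there are $G_j\in L^2(\mathbb R^+\times H^\sigma,dt\,d\mu)$ such that*
$$\iint\rho(t)\,P_tf\;\partial_{\chi_j}^*g\,d\mu\,dt=\iint\rho(t)\,G_j\,g\,d\mu\,dt\tag{A.2}$$
*for all $\rho\in C_c^\infty(0,\infty)$ and all cylindrical $g$.*

**Proof of Proposition A.2.**

*Step 1: finite dimensions.* In the truncated system the high modes evolve by $S(t)$, which preserves their Gaussian law. The low modes form a diffusion on $E_N$ with generator
$$L_N=X_{H_N}-\sum_j\partial_j^*\partial_j,\qquad H_N=H|_{E_N},\quad\partial_j=\partial_{\Pi_N\chi_j}.$$
Adjoints are taken with respect to $\mu_N$. The diffusion does not explode, since $H_N$ is coercive and $L_NH_N\le C_N(1+|H_N|)$.

Multiply the vector fields $X_{H_N}$ and $\partial_j$ by a smooth cutoff of $H_N$. The resulting generator has smooth, compactly supported coefficients, and its Hamiltonian part is still antisymmetric. Integration by parts is then justified. It gives invariance, the analogue of (A.1), and the $L^2$ energy identity.

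Remove the cutoff, using non-explosion. Invariance and the analogue of (A.1) persist, and the energy identity leaves the inequality
$$\Big|\iint P^N_tf\;\partial_j^*\psi\,d\mu_N\,dt\Big|\le\|f\|_{L^2(\mu_N)}\,\|\psi\|_{L^2(dt\,d\mu_N)}\tag{A.3}$$
for finite sums $\psi$ of products $\rho(t)g(u)$.

*Step 2: global existence.* The integrals $\int\|F(\Pi_Nu)\|_{H^\sigma}\,d\mu_N$ are bounded uniformly in $N$. Duhamel's formula and stationarity therefore give
$$\mathbb E_{\mu_N}\sup_{t\le T}\|u^N(t)\|_{H^\sigma}\le C_T.$$
By Fatou's lemma, $\liminf_N\sup_{t\le T}\|u^N(t)\|_{H^\sigma}$ is finite for almost every $(u_0,W)$.

Iterating Lemma A.1 gives $u^N\to u$ on compact subintervals of the maximal interval of existence. So $u$ stays bounded up to time $T$, and it is global.

*Step 3: passage to the limit.* For bounded continuous $f$, we have $P_t^Nf\to P_tf$ boundedly and almost everywhere. Hence invariance, (A.1) and (A.3) pass to the limit. The Riesz representation theorem turns the limit of (A.3) into (A.2). ∎

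By uniqueness, the process does not depend on the choice of $d$ and $\sigma$.

### A.3. Hölder regularity along arcs

**Lemma A.3.** *For $\mu_0\otimes\mu_0$-almost every $(u,u')$ there is $T>0$ such that*
$$(\vartheta,t)\mapsto\Phi_t(u\cos\vartheta+u'\sin\vartheta)$$
*is continuous from $[0,\pi/2]\times[-T,T]$ into $C^\alpha$.*

**Proof of Lemma A.3.** Restrict to the event $\|u\|_{H^\sigma}+\|u'\|_{H^\sigma}<R$, and take $T=\tau(R)$. By Lemma A.1 and the equation, the map is Lipschitz into $H^{-2}$, with a constant depending only on $R$.

For each $\vartheta$, the point $u\cos\vartheta+u'\sin\vartheta$ has law $\mu_0$, and $\mu_0\le C_R\,\mu$ on $B_R$. Fix $\alpha<\alpha'<1/2$. By invariance of $\mu$, each moment of the $C^{\alpha'}$ norm of the map, on this event, is bounded uniformly in $(\vartheta,t)$.

For some $\nu>0$, interpolation gives
$$\|h\|_{C^\alpha}\le C\|h\|_{H^{-2}}^{\nu}\|h\|_{C^{\alpha'}}^{1-\nu}.$$
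So the $q$-th moments of the increments in $C^\alpha$ are $O\big((|\vartheta-\vartheta'|+|t-t'|)^{\nu q}\big)$ for every $q$.

Kolmogorov's criterion gives a version that is continuous in $C^\alpha$. It coincides with the original map, which is continuous in $H^\sigma$. Finally, let $R\to\infty$. ∎
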